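\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\X}{{\mathbb X}}
\newcommand{\E}{{\bf E}}
\newcommand{\bk}{{\mathbf k}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vk}{\varkappa}
\newcommand{\vt}{\vartheta}
\newcommand{\cE}{{\cal E}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cI}{{\cal I}}
\newcommand{\cJ}{{\cal J}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cN}{{\cal N}}
\newcommand{\sC}{{\sf C}}
\newcommand{\sU}{{\sf U}}
\newcommand{\sV}{{\sf V}}
\newcommand{\sx}{{\sf x}}
\newcommand{\sz}{{\sf z}}
\newcommand{\sa}{{\sf a}}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\mathop{\rm Re}\nolimits}
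\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{Kinetic limit for the damped/driven cubic Schr\"odinger equation: infinite time and stationary measures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the cubic Schr\"odinger equation on a generic flat torus of size $L$ and dimension $d\ge3$, with a nonlinearity of strength $\eps\sqrt\nu$, a hyperviscosity of strength $\nu$ and a white in time force of strength $\sqrt\nu$. Here $\nu=L^{-2-\delta}\to0$, while $\eps$ is small but fixed, so that collisions, damping and driving act on the same time-scale. We prove that the Fourier modes of the exact solution become independent Gaussian variables whose variances solve the damped/driven wave kinetic equation, uniformly over $\exp(L^c)$ kinetic times. If the force makes rare random pauses (they may be exponentially rare), this holds uniformly on the whole half-line, and the moments of every stationary measure converge to those of the Gaussian measure given by the steady state of the kinetic equation. The proof estimates the operator norm of the derivative of the solution with respect to the noise, and needs no Feynman diagrams of growing order.
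\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Equations}
Let $d\ge3$ and let $A$ be a positive definite symmetric $d\times d$ matrix. On $\T^d_L=\R^d/2\pi L\Z^d$ we set $\Delta=\sum A_{ij}\partial_i\partial_j$. Up to a linear change of variables this is the Laplacian of a general flat torus. Our object is the equation
\begin{equation}\label{NLS}
u_t-i\Delta u+i\eps\sqrt\nu\,|u|^2u=-\nu(1-\Delta)^ru+\sqrt\nu\,\theta(\nu t)\,L^{-d/2}\frac d{dt}\sum_{k}b(k)\beta_k(t)e^{ik\cdot x}.
\end{equation}
Here $k\in\Z^d_L=L^{-1}\Z^d$, the function $b\in C_0^\infty(\R^d)$ is real, and the real and imaginary parts of the $\beta_k$'s are independent standard Wiener processes. The measurable function $\theta$ takes values in $[0,1]$ and modulates the force. For $\theta\equiv1$ this is the model of Zakharov and L'vov \cite{ZL}.

Write $u=L^{-d/2}\sum u_ke^{ik\cdot x}$ and put
$$
\omega_k=k\cdot Ak,\qquad \gamma_k=(1+\omega_k)^r,\qquad \rho=\nu^{-1/2}L^{-d}.
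$$
In the slow time $\tau=\nu t$, and with new Wiener processes, the equation reads
\begin{equation}\label{ueq}
\dot u_k+i\nu^{-1}\omega_ku_k=-\gamma_ku_k-i\eps\rho\sum_{k_1-k_2+k_3=k}u_{k_1}\bar u_{k_2}u_{k_3}+\theta(\tau)b(k)\dot\beta_k .
\end{equation}
For the initial-value problem we take
\begin{equation}\label{data}
u_k(0)=a(k)g_k ,
\end{equation}
where $a\in C_0^\infty(\R^d)$ is real (it may vanish) and the $g_k$ are independent complex Gaussians with $\E|g_k|^2=1$, independent of the force.

\subsection{Weak Turbulence}
The theory of weak turbulence (WT) predicts that for $\nu\to0$ and $L\to\infty$ the energy spectrum $\E|u_k(\tau)|^2$ follows the {\it wave kinetic equation}
\begin{equation}\label{WKE}
\dot m=-2\gamma m+\eps^2K(m)+2\theta^2b^2 ,
\end{equation}
$$
K(m)(k)=4\pi\int\big(m_1m_2m_3+m_0m_1m_3-m_0m_1m_2-m_0m_2m_3\big)\,\delta(\Omega)\,dk_1dk_3 .
$$
Here $m_j=m(k_j)$, $k_0=k$, $k_2=k_1+k_3-k$ and
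\begin{equation}\label{Om}
\Omega=\omega_{k_0}-\omega_{k_1}+\omega_{k_2}-\omega_{k_3}=2(k_1-k)\cdot A(k_3-k).
\end{equation}

The main assertions of WT concern the statistically stationary regime, whose spectrum is sought as a steady state of \eqref{WKE}. This presupposes that the limit $\tau\to\infty$ commutes with the kinetic limit. Kuksin and Maiocchi \cite{KM} described the limit $\nu\to0$ of solutions and of stationary measures for a fixed $L$, and posed the problem of including the limit $L\to\infty$. They observed that the balance relations for a stationary measure do not determine its spectrum. We send $\nu$ and $L^{-1}$ to zero together, and our aim is to reach the stationary regime.

\subsection{Kinetic limits for the Schr\"odinger equation}
For the hamiltonian equation with random data, after the work \cite{BGHS}, Deng and Hani derived the kinetic equation on a short kinetic interval \cite{DH1}, and then on any fixed interval where it has a regular solution \cite{DH2}. Collot and Germain \cite{CG} found that generic non-rectangular tori are better behaved than the square one when the kinetic time exceeds $L^2$. On these tori, which we also use, they controlled solutions up to the kinetic time with an arbitrarily small polynomial loss.

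For the damped/driven equation, Dymov and Kuksin \cite{DK} proved a kinetic approximation, uniform in time, for the second order truncation of the series in $\eps$. Its error is a power of $\eps$. The same was done in \cite{DKMV} for the iterated limit of \cite{KM}, which leads to a modified kinetic equation. Exact solutions were treated by Grande and Hani \cite{GH} and by Dymov \cite{Dym}, in subcritical scalings, where the effect of collisions tends to zero. Existence and uniqueness of stationary measures for fixed parameters is a well developed subject, see \cite{KS}, but its estimates are not uniform in the kinetic limit. We know of no earlier derivation of \eqref{WKE} for exact solutions on unbounded intervals of the kinetic time, or for stationary measures.

\subsection{Results}
For $\bk=(k_1,\dots,k_p,l_1,\dots,l_p)\in(\Z^d_L)^{2p}$ denote
$$
M_\bk(u)=\prod_{j=1}^pu_{k_j}\bar u_{l_j},\qquad
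\Gamma_\bk(m)=\sum_{\pi\in S_p}\prod_{j=1}^p m(k_j)\,\delta_{k_j,l_{\pi(j)}} .
$$
So $\Gamma_\bk(m)$ is the mean of $M_\bk$ for independent complex Gaussian modes with variances $m(k)$. The case $p=1$ gives the energy spectrum.

The following is assumed in all three theorems. The matrix $A$ belongs to a set of full Lebesgue measure, defined in Appendix~\ref{aB}, and
$$
\nu=L^{-2-\delta},\qquad 0<\delta<1/10,\qquad r\ge r_0,\qquad 0<\eps\le\eps_0 .
$$
The number $r_0$ and the exponent $c>0$ below depend only on $d$ and $\delta$. The number $\eps_0>0$ depends also on $A,r,a,b$, but not on $L$. The order $p$ is arbitrary and fixed. By $m^\theta(\tau)$ we denote the solution of \eqref{WKE} with $m^\theta(0)=a^2$. For $\theta\equiv1$ it converges exponentially to a steady state $m_*$,
\begin{equation}\label{steady}
2\gamma m_*=\eps^2K(m_*)+2b^2 ,
\end{equation}
see Section~\ref{s21}.
\medskip

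\noindent{\bf Theorem 1.} Let $\theta$ be non-random, for example $\theta\equiv1$. Then the solution of \eqref{ueq}, \eqref{data} satisfies
$$
\sup_{0\le\tau\le\exp(L^c)}\ \sup_\bk\big|\E M_\bk(u(\tau))-\Gamma_\bk(m^\theta(\tau))\big|\to0\quad\text{as }L\to\infty,
$$
uniformly in $\theta$.
\medskip

Now let the force make pauses. Namely, let $\theta(\tau)$ be a Markov chain on $\{0,1\}$, independent of $g$ and $\beta$, which jumps from $0$ to $1$ at rate one and from $1$ to $0$ at a rate $\vk=\vk(L)$,
\begin{equation}\label{kappa}
\exp(-L^c)\le\vk\le1 .
\end{equation}

\noindent{\bf Theorem 2.} Under \eqref{kappa} the solution of \eqref{ueq}, \eqref{data} satisfies
$$
\sup_{0\le\tau<\infty}\ \sup_\bk\big|\E M_\bk(u(\tau))-\E\,\Gamma_\bk(m^\theta(\tau))\big|\to0\quad\text{as }L\to\infty .
$$
If $\theta(0)=1$ and $\vk\to0$, then $m^\theta$ may be replaced by the solution with $\theta\equiv1$.
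\medskip

The pair $(u,\theta)$ is a Markov process, and it has a stationary measure. Let $\mu^L$ be any such measure. Let $m^\theta_*(\tau)$, $\tau\in\R$, be the stationary solution of \eqref{WKE} driven by the stationary chain $\theta$ (see Section~\ref{s21}).
\medskip

\noindent{\bf Theorem 3.} Under \eqref{kappa},
$\ \sup_\bk|\int M_\bk\,d\mu^L-\E\,\Gamma_\bk(m^\theta_*(0))|\to0$. If $\vk\to0$, then
$$
\sup_\bk\Big|\int M_\bk\,d\mu^L-\Gamma_\bk(m_*)\Big|\to0\quad\text{as }L\to\infty .
$$
In particular, in the latter case the energy spectrum of $\mu^L$ converges to the solution $m_*$ of \eqref{steady}.
\medskip

There is no error in $\eps$ in these statements: the limit is the solution of the full nonlinear kinetic equation.

Two things are not proved. For $\theta\equiv1$ Theorem~1 shows that the solution reaches the state $m_*$ and stays there for an exponentially long time, but we do not identify the stationary measure. We cannot exclude another state with a still longer life, and the pauses serve only to destroy such a state. Also, since $\eps$ is small, there is no wide inertial range, and the theorems say nothing about the Kolmogorov--Zakharov spectra.

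\subsection{The method}
We regard the solution $v$ as a function of the Gaussian data and measure it by the operator norm of its derivative $Dv$. The derivative of a cubic expression in $v$ is $Dv$ multiplied by a random matrix, quadratic in $v$. The Maurey--Pisier inequality bounds the norm of this matrix by $\|Dv\|^2$ times the norm of the same matrix with $v$ replaced by independent Gaussian vectors. So the estimate closes, and the nonlinearity becomes a bounded multilinear map in a Banach space of random vectors. Its integral over a time $h$ has norm $\sqrt h$, and the next iterate has norm $h$. Hence the equation may be solved as a rough differential equation, and the damping makes the bounds uniform in time. Only matrices with one or two interaction vertices have to be estimated, but this must be done without logarithmic losses.

Several ingredients are borrowed. The rough path view of a dispersive equation is due to Gubinelli \cite{Gub}, and the induction on scales follows Davie \cite{Dav}. Norms of flattenings of tensors were brought to dispersive equations by Deng, Nahmod and Yue \cite{DNY}. Black, Drogin and Hern\'andez \cite{BDH} replaced diagrams by random matrix bounds for the linear equation with a random potential. The Malliavin derivative was used for a critical parabolic problem in \cite{CD}. Lemma~\ref{lK} belongs to the family of Khintchine inequalities without logarithms \cite{BBH}; on the use of creation and annihilation operators for such bounds see \cite{BKN}. Lemma~\ref{lgraph} is a qualitative form of the dominance of regular couples in \cite{DH1}, and the kinetic equation is extracted from increments of the spectrum as in \cite{DK}.
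\medskip

\noindent{\bf Notation and Agreement.} We fix a sufficiently small $\eta=\eta(d,\delta)>0$, take $c=\eta/2$, and set
$$
R=2\lfloor L^\eta\rfloor,\quad P=R^2,\quad \vt=L^{-\delta/3},\quad \ell=\log^2L,\quad T_L=e^{R/10}.
$$
The period $L$ is always large. Then
\begin{equation}\label{par}
P^2\vt\le R^{-2},\qquad \rho L^{d/2}\le\vt .
\end{equation}
{\it Constants} never depend on $L$, $\theta$, $\eps\le\eps_0$ or time. We write $X\lessapprox Y$ if $X\le CR^{C'}Y$, where $C'$ depends only on $d$. We put $\lan\xi\ran=1+|\xi|$.

\noindent{\it Balls and weights.} A {\it ball} has radius bounded by a constant and centre in $\{|k|\le R^3\}$. Estimates are uniform in the centre. A {\it weight} is a function supported in a ball. It is {\it smooth} if $|\partial^\alpha f|\le C_\alpha$, and {\it $R$-smooth} if $|\partial^\alpha f|\le C_\alpha R^{|\alpha|}$, for all $\alpha$.

\noindent{\it Tensors.} The indices of a tensor are called {\it legs}, and their values {\it momenta}. A {\it flattening} is the matrix obtained by declaring some legs to be row indices and the others column indices, both groups being non-empty. Its norm is the $\ell^2$ operator norm.

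\section{Preliminaries}
\subsection{Apriori estimates}\label{s21}
We take $r_0>d$. Then the equation is a subcritical parabolic one, well posed in $L_2$, and its solutions are smooth for $\tau>0$. The nonlinearity preserves the $L_2$-norm, so for a non-random $\theta$ Ito's formula gives
\begin{equation}\label{apr}
\E|u(\tau)|^{2p}_{\ell^2}\le e^{-\tau}\E|u(0)|_{\ell^2}^{2p}+C_pL^{dp}.
\end{equation}
Stationary measures for $(u,\theta)$ exist by the Bogolyubov--Krylov argument, and by \eqref{apr} each of them has finite moments (cf.~\cite{KS}).

Put $v_k=e^{i\omega_k\tau/\nu+i\varphi(\tau)}u_k$, where $\dot\varphi=2\eps\rho|u|^2_{\ell^2}$ and $\varphi(0)=0$. Then $M_\bk(v)=M_\bk(u)$. By L\'evy's theorem the rotated noises again are standard independent Wiener processes, and
\begin{equation}\label{veq}
dv=\big(-\gamma v+\eps\cN_\tau(v,v,v)+\eps\cN^0(v,v,v)\big)d\tau+\theta b\,d\beta,
\end{equation}
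$$
\cN_\tau(v^1,v^2,v^3)_k=-i\rho\!\!\sum_{\substack{k_1-k_2+k_3=k\\ k_1,k_3\ne k}}\!\!e^{i\Omega\tau/\nu}v^1_{k_1}\bar v^2_{k_2}v^3_{k_3},\qquad
\cN^0(v^1,v^2,v^3)_k=i\rho\,v^1_k\bar v^2_kv^3_k .
$$
Both trilinear maps have norm at most $\rho$ in $\ell^1$.

Let $\cM$ be the space of continuous functions on $\R^d$ with finite norm $|m|_\cM=\sum_{j\in\Z^d}\sup_{j+[0,1]^d}|m|$. By \eqref{Om}, the measure $\delta(\Omega)dk_1dk_3$ of a product of two unit cubes is bounded uniformly in $k$ and in the cubes. So $K$ comes from a bounded trilinear map in $\cM$. Fix a large ball $\cM_0\subset\cM$ around the origin. If $\eps_0$ is small, Duhamel's formula and Gronwall's lemma show that $\cM_0$ is invariant for \eqref{WKE}, and that solutions in it satisfy
\begin{equation}\label{contr}
|m(\tau)-m'(\tau)|_\cM\le e^{-\tau}|m(0)-m'(0)|_\cM+C\int_0^\tau e^{-(\tau-s)}|\theta-\theta'|\,ds .
\end{equation}
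Hence for any $\theta$ defined on $\R$ there is a unique solution $m^\theta_*(\tau)\in\cM_0$, $\tau\in\R$. For $\theta\equiv1$ it is the steady state $m_*$.

\subsection{Counting of quasi-resonances}
A {\it quadruple} consists of four vectors $k_j\in\Z^d_L$ with signs $\iota_j$, two of each kind, such that $\sum\iota_jk_j=0$. We put $\Omega=\sum\iota_j\omega_{k_j}$. It does not change if all four vectors are translated by the same vector. In $\cN_\tau$ the signs of $k_0,\dots,k_3$ are $+,-,+,-$, and conjugation reverses them. A quadruple is {\it trivial} if two vectors of opposite signs coincide. Only non-trivial quadruples enter $\cN_\tau$.

Fix two vectors $k,k'$ of a quadruple, where $k\ne k'$ if their signs are opposite. Call the other two $x$ and $\tilde x$. Then $\tilde x$ is determined by $x$, at most two values of $x$ give a trivial quadruple, and, for a suitable choice of which vector is $x$,
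\begin{equation}\label{chan}
\pm\Omega=2(k-k')\cdot A(x-k)\quad\text{or}\quad \pm\Omega=2(x-k)\cdot A(x-k'),
\end{equation}
for opposite and equal signs of $k,k'$ respectively. For weights $f_1,f_2$ and $j\in\R$ set
$$
S_{kk'}(\sigma)=L^{-d}\sum_xf_1(x)f_2(\tilde x)e^{i\sigma\Omega},\qquad
N_j(k,k')=\#\{x\text{ in a ball}:|\Omega/\nu-j|\le1\}.
$$
For a function of $k'$ let $\|F\|_*^2=L^{-d}\sum|F(k')|^2$, the sum being over a ball.

\begin{lemma}\label{lcount}
For almost every $A$ the following holds, uniformly for $k$ in a ball.

i) $\rho N_j(k,k')\le\vt$ and $\|N_j(k,\cdot)\|_*\le CL^d\nu$.

ii) Let the signs of $k,k'$ be opposite and the weights be $R$-smooth (they may depend on $\sigma$). Then
$\big\|\int_{\sqrt L\le|\sigma|\le R/\nu}|S_{k\,\cdot}(\sigma)|\,d\sigma\big\|_*\le R^{-1}$.

iii) Let $H(k,k')=\int e^{i\xi\sigma}\chi(\sigma)S_{kk'}(\sigma)d\sigma$, where $\xi\in\R$, and $\chi$ is supported in $[0,\nu^{-1}]$ and has total variation at most one on $\R$. If $|f_1|,|f_2|\le1$, then
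\begin{equation}\label{H1}
L^{-d}\sum_{k\text{ in a ball}}\|H(k,\cdot)\|_*^2\le C .
\end{equation}
If one weight is smooth and the other has Lipschitz norm at most one, then
\begin{equation}\label{H2}
\|H(k,\cdot)\|_*\le C\quad\text{for each }k.
\end{equation}

iv) Let $F(k_1,k_3,\alpha)$ range over an equicontinuous family, vanish for $k_1$ or $k_3$ outside a fixed compact set, and satisfy $|F|\le C\lan\alpha\ran^{-2}$. Then, uniformly in $F$ and in bounded $k$, with $\Omega$ from \eqref{Om},
$$
\rho^2\sum_{k_1,k_3\ne k}F(k_1,k_3,\Omega/\nu)-\int F(k_1,k_3,\alpha)\,\delta(\Omega)\,dk_1dk_3\,d\alpha\to0 .
$$
\end{lemma}

The lemma is proved in Appendix~\ref{aB}. An {\it elementary tensor} $T$ has four legs, each confined to a ball. It equals $\rho$ on the non-trivial quadruples with $|\Omega/\nu-j|\le1$, for some $j$, and vanishes elsewhere. By i) and Schur's test its flattenings with one or two row indices satisfy
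\begin{equation}\label{flat}
\|T\|_{1|3}\le C,\qquad \|T\|_{2|2}\le\vt .
\end{equation}
Indeed, three legs determine the fourth, so $\|T\|^2_{1|3}$ is the largest sum of $T^2$ with one leg fixed. This is at most $C\rho^2L^{2d}\nu=C$.

\subsection{A Banach space of random vectors}
Our Gaussian data are $(g_k,g_k',\beta_k)$, $k\in\Z^d_L$, where $g'$ is an auxiliary independent copy of $g$. By $\cF_s$ we denote the sigma-algebra generated by $g,g'$ and $\beta|_{[0,s]}$.

A {\it field of order $n$}, $0\le n\le R$, is a random vector $v=(v_k)$ with a finite non-random support and with two properties. Its components belong to the sum of the Wiener chaoses of degrees $\le2n+1$. And if the data with index $l$ are multiplied by $e^{i\phi+il\cdot z}$ for all $l$, where $\phi\in\R$, $z\in\R^d$, then $v_k$ is multiplied by $e^{i\phi+ik\cdot z}$. By the second property, the mean of a product of components of fields and of their conjugates vanishes unless both the signs and the signed momenta sum to zero.

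Let $Dv$ be the Malliavin derivative, regarded as a real-linear operator from the Cameron--Martin space to $\ell^2$. Set
$$
|v|_0=\big\|\,\|Dv\|_{op}\big\|_{L^{P/n}}
$$
(for $n=0$ the derivative is non-random). By the Gaussian Poincar\'e inequality, see \eqref{MP},
\begin{equation}\label{poin}
\|v_k\|_{L^p}\le C\sqrt p\,|v|_0,\qquad 2\le p\le R .
\end{equation}

For $e\in\Z^d_L$ with $|e|=1/L$ define the Galilean shift $\Theta_e$ as follows: $(\Theta_ev)_k$ is $v_{k+e}$, with the data of index $l$ replaced by those of index $l-e$. This is an isometry for $|\cdot|_0$, and it commutes with $\cN_\tau$ and $\cN^0$. Put
$$
|v|_1=|v|_0+c_1L\max_e|\Theta_ev-v|_0 .
$$
The covariance $k\mapsto\E v_k\bar v'_k$ is bounded by $C|v|_0|v'|_0$, and its Lipschitz constant on $\Z^d_L$ is at most $C|v|_1|v'|_1$. For a function $f$ we have
\begin{equation}\label{mult}
|fv|_1\le\sup|f|\,|v|_1+c_1\sup|\nabla f|\,|v|_0 ,
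\end{equation}
where the suprema are over the $1/L$-neighbourhood of the support of $v$.

Let $\phi_j=\phi_0(\cdot-j)$, $j\in\Z^d$, be a partition of unity, $\phi_0\in C_0^\infty$. The space $\X$ consists of collections $v=(v^{(0)},\dots,v^{(R)})$, where $v^{(n)}$ is a field of order $n$ supported in $\{|k|\le(2n+1)R\}$. Its norm is
$$
\|v\|=\sum_n\sum_j|\phi_jv^{(n)}|_1 .
$$
The maps $\cN_\tau$ and $\cN^0$ act in $\X$ by sending orders $n_1,n_2,n_3$ to the order $n_1+n_2+n_3+1$. Terms of order greater than $R$ are discarded.

We have $|\partial^\alpha\gamma|\le C_\alpha\gamma$, and the values of $\gamma$ on a ball are comparable. So by \eqref{mult} we may fix $c_1>0$ such that
\begin{equation}\label{semi}
\|e^{-\gamma t}v\|\le e^{-3t/4}\|v\|,\qquad t\ge0 .
\end{equation}

\section{Kinetic theorems for equation \eqref{ueq}}
\subsection{Equation \eqref{veq} in the space $\X$}
In $\X$ equation \eqref{veq} is triangular. Its solution ${\bf v}(\tau)=(v^{(n)}(\tau))$ with the data \eqref{data} is formed by the first terms of the series in $\eps$, the term $v^{(n)}$ being proportional to $\eps^n$. Similarly, let $U^{(n)}(t,s)$ be the term of order $\eps^n$ in the propagator of the linearised equation. Let $\Pi$ be the multiplication by $\psi(k/R)$, where $\psi\in C_0^\infty(\{|k|<1\})$, $0\le\psi\le1$, and $\psi=1$ for $|k|\le1/2$.

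For an initial time $s$ let $\cI[f_1,f_2,f_3](t)$ be the symmetrisation of
$\int_s^te^{-\gamma(t-\tau)}\cN_\tau(f_1,f_2,f_3)\,d\tau$. For an $\cF_s$-measurable $v\in\X$ put $y(\tau)=e^{-\gamma(\tau-s)}v$ and
\begin{gather*}
Z_{st}=\int_s^te^{-\gamma(t-\tau)}\theta b\,d\beta,\qquad Y^1_{st}(v)=\cI[y,y,y](t),\\
Y^2_{st}(v)=3\,\cI\big[y,y,Z_{s\,\cdot}+\eps Y^1_{s\,\cdot}(v)\big](t),\\
\Psi_{st}(v)=y(t)+Z_{st}+\eps Y^1_{st}(v)+\eps Y^2_{st}(v).
\end{gather*}
Clearly $\|Z_{st}\|\le C_Z\sqrt{t-s}$. The other terms are controlled by the next lemma, which is the main estimate of this work.

\begin{lemma}\label{lmulti}
Let $h=t-s\in[R^{-1},1]$, $\|v_i\|\le1$, $y_i(\tau)=e^{-\gamma(\tau-s)}v_i$ and $\xi\in\R$. Then
\begin{gather}
\Big\|\int_s^te^{i\xi\tau}\cN_\tau(v_1,v_2,v_3)\,d\tau\Big\|+\big\|\cI[y_1,y_2,y_3](t)\big\|\le C\sqrt h,\label{m1}\\
\big\|\cI\big[y_1,y_2,\cI[y_3,y_4,y_5]\big](t)\big\|\le Ch,\label{m2}\\
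\big\|\cI[y_1,y_2,Z_{s\,\cdot}](t)\big\|\le Ch\quad\text{if $v_1,v_2$ are $\cF_s$-measurable},\label{m3}\\
\|\cN_\tau(v_1,v_2,v_3)\|\le L^4,\qquad\|\cN^0(v_1,v_2,v_3)\|\le C\rho P.\label{m4}
\end{gather}
This remains true if $\gamma$ is replaced by $\gamma-\frac12$ in some of the exponents.
\end{lemma}

\begin{theorem}\label{tseries}
If $\eps_0$ is small, then for all $t\ge s\ge0$, $n\le R$ and $h=2^{-j}\in[R^{-1},1]$,
\begin{gather}
\|v^{(n)}(t)\|\le C2^{-n},\qquad \|{\bf v}(t)-e^{-\gamma t}{\bf v}(0)\|\le C\sqrt t+R^{-1/4},\label{t1}\\
\|{\bf v}(s+h)-\Psi_{s,s+h}({\bf v}(s))\|\le Ch^{5/4},\label{t2}\\
\big\|\,\|U^{(n)}(t,s)\Pi\|_{op}\big\|_{L^R}\le CR^d\,2^{-n}e^{-(t-s)/2}.\label{t3}
\end{gather}
\end{theorem}

The lemma and the theorem are proved in Section~\ref{s5}. Now let $V=v^{(0)}+\dots+v^{(R)}$. In Section~\ref{s4} we prove

\begin{theorem}\label{tlimit}
As $L\to\infty$, $\ \E M_\bk(V(\tau))-\Gamma_\bk(m^\theta(\tau))\to0$, uniformly in $\tau\ge0$, $\bk$ and non-random $\theta$.
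\end{theorem}

\subsection{Solutions of the initial-value problem}
\begin{proposition}\label{pstab}
Let $\theta$ be non-random and $r\ge r_0(d,\delta)$. There is an event of probability at least $1-e^{-R}$, defined in terms of $g$ and $\beta$, on which every solution of \eqref{veq} with $|v(0)-ag|_{\ell^1}\le e^{-\ell}$ satisfies
$$
|v(\tau)-V(\tau)|_{\ell^1}\le e^{-\ell/2},\qquad 0\le\tau\le T_L .
$$
\end{proposition}

\begin{proof}
In this proof norms are taken in $\ell^1$, and the exponents in $L^C$ depend only on $d$. Let $\cL(\tau)$ be the differential of the nonlinearity in \eqref{veq} at $V(\tau)$, so that $\|\cL\|\le|V|^2$. Let $U(t,s)$ be the propagator of $-\gamma+\frac12+\cL$, and let $U'(t,s)=e^{(t-s)/2}\sum_{n\le R}U^{(n)}(t,s)\Pi$.

The process $V$ solves \eqref{veq} with a discrepancy $\cE(\tau)$, and $U'$ solves the equation for $U$ with a discrepancy $\cE'(t,s)$. They consist of the triple products with $n_1+n_2+n_3\ge R$. All these objects involve fewer than $L^{d+1}$ modes. By \eqref{poin}, \eqref{t1} and \eqref{t3}, the $L^R$-norms of $|V|$ and $\|U'\|$ are at most $L^C$, and the $L^{R/3}$-norms of $|\cE|$ and $\|\cE'\|$ are at most $L^C2^{-R}$. So by Chebyshev's inequality and the union bound, with probability at least $1-e^{-R}$,
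\begin{gather*}
\int_j^{j+1}|V|^4d\tau\le L^{C_1}\quad(j=0,1,\dots,\lfloor T_L\rfloor),\qquad \int_0^{T_L}|\cE|\,d\tau\le e^{-R/2},\\
\|U'(t,s)\|\le L^C,\qquad\int_s^{T_L}\|\cE'(\tau,s)\|\,d\tau\le e^{-R/2}
\end{gather*}
for all $s\le t\le T_L$ from the grid $L^{-C_1}\Z$.

Let $\Lambda<\infty$ be the supremum of $\|U(t,s)\|$ over $0\le s\le t\le T_L$. Over one step of the grid $\int\|\cL\|\le C$. So, up to a constant factor, $\Lambda$ is attained on the grid. There $\|U\Pi\|\le L^C+\Lambda e^{-R/2}$ by Duhamel's formula. On the support of $1-\Pi$ we have $\gamma-\frac12\ge C^{-1}R^{2r}$, and therefore
$$
\|U(t,s)(1-\Pi)\|\le1+\Lambda\int_s^t\|\cL(\tau)\|e^{-C^{-1}R^{2r}(\tau-s)}d\tau\le1+\Lambda L^CR^{-r}.
$$
Choose $r_0$ so that $L^CR^{-r_0}\to0$. Then $\Lambda\le L^C$.

Finally, for $w=v-V$ and $w^*(t)=\sup_{[0,t]}|w|$ Duhamel's formula gives
$$
w^*\le L^C\big(e^{-\ell}+e^{-R/2}+w^{*2}+w^{*3}\big),\qquad t\le T_L .
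$$
As $w^*$ is continuous, the assertion follows.
\end{proof}

\noindent{\it Proof of Theorem 1.} By \eqref{apr}, \eqref{poin} and \eqref{t1}, the moments of $v_k$ and $V_k$ of any fixed order grow at most polynomially in $L$. Since $e^{-\ell/2}$ and $e^{-R}$ decay faster than any power of $L$, Proposition~\ref{pstab} gives $\E M_\bk(v(\tau))-\E M_\bk(V(\tau))\to0$ uniformly for $\tau\le T_L$. It remains to apply Theorem~\ref{tlimit}.\qed

\subsection{Infinite time and stationary solutions}
\noindent{\it Proof of Theorem 2.} For $\tau\le T_L$ we condition on $\theta$ and use the proof above. Let $\tau>T_L$, and divide $[\tau-T_L,\tau]$ into segments of length $4\ell+1$. Whatever the past, $\theta$ vanishes during the last $4\ell$ units of time of a segment with probability at least $C^{-1}\vk e^{-4\ell}$. Since $\vk\ge T_L^{-1/2}$, with probability at least $1-e^{-R}$ there is a pause $[s,s+4\ell]\subset[\tau-T_L,\tau]$. We condition on such a path $\theta$. Then $s$ is non-random.

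By \eqref{apr}, $|u(s)|_{\ell^2}\le e^{\ell/2}$ outside an event of probability $CL^de^{-\ell}$. During the pause $\frac d{d\tau}|u|^2_{\ell^2}=-2\sum\gamma_k|u_k|^2$. So $\sum\gamma_k|u_k|^2\le e^{-5\ell}$ at some moment in $[s+3\ell,s+3\ell+1]$, and at this moment $|u|_{\ell^1}\le CL^{d/2}e^{-5\ell/2}\le e^{-\ell}$. From then on the $\ell^1$-norm decreases till the end of the pause, as its derivative is at most $-|u|_{\ell^1}+\rho|u|^3_{\ell^1}$.

We now apply Proposition~\ref{pstab} and Theorem~\ref{tlimit} with $a=0$ and with the initial time $s+4\ell$. They show that the conditional mean of $M_\bk(u(\tau))$ equals $\Gamma_\bk(m(\tau))+o(1)$, where $m$ solves \eqref{WKE} and $m(s+4\ell)=0$. By \eqref{contr}, $|m^\theta(s+4\ell)|_\cM\le Ce^{-4\ell}$, so that $m(\tau)-m^\theta(\tau)=o(1)$. The exceptional events contribute $o(1)$ by \eqref{apr}. This proves the first assertion. The second follows from \eqref{contr}, since $\theta(0)=1$ implies $\E(1-\theta(s))\le\vk$.\qed
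\medskip

\noindent{\it Proof of Theorem 3.} Let $(u,\theta)(\tau)$ be a stationary solution with the law $\mu^L$. For $\tau>T_L$ the previous argument uses the initial data only through \eqref{apr}, conditionally on $\theta$. The conditional moments of $u(0)$ depend only on $\theta(0)$ and are finite. So the argument applies if $\tau$ is large enough in terms of $\mu^L$, and gives
$$
\int M_\bk\,d\mu^L=\E\,\Gamma_\bk(m^\theta(\tau))+o(1),
$$
where $o(1)$ is uniform in such $\tau$. Letting $\tau\to\infty$ and using \eqref{contr} we get the first assertion. Again by \eqref{contr}, $\E|m_*^\theta(0)-m_*|_\cM\le C\vk$, which gives the second.\qed

\section{Explicit calculation of the limit}\label{s4}
Here we prove Theorem~\ref{tlimit}. Due to \eqref{t1}, it is enough to study
$$
x=v^{(0)}(s)+\dots+v^{(n)}(s)
$$
for a {\it fixed} $n$. In Section~\ref{s41} the constants may depend on $n$.

\subsection{Diagrams of a fixed order}\label{s41}
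By the formulas of Duhamel and Wick, a joint cumulant of components of $x$ and $\bar x$ is a finite sum over connected diagrams. The same holds if some of the factors are replaced by the iterates $\cI$ of $x$ over $[s,s+h]$. A vertex of a diagram is an occurrence of the nonlinearity. An edge is a line of a Duhamel tree, or two paired leaves, and it joins legs of opposite signs. The roots are the external legs, and their momenta are prescribed. If there are two of them, we join them into a {\it marked edge} and call the diagram {\it closed}. As $a$ and $b$ have compact supports, all momenta lie in a fixed ball.

Put an elementary tensor at each vertex of the type $\cN_\tau$, put $\rho$ times the indicator of equal momenta at each vertex of the type $\cN^0$, and sum over the momenta which are not prescribed. The supremum of the results is called the {\it size} of the diagram. We claim that
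\begin{equation}\label{size}
|\text{contribution of a diagram}|\le\ell^C\cdot\text{size}+L^{-1}.
\end{equation}
Indeed, the contribution is an integral over the times of the vertices and of the paired Wiener increments. Each line of a tree gives the factor $e^{-\gamma_kt}{\bf 1}_{t>0}$, where $t$ is a difference of two times. The part of the integral where some time is less than $s-\ell$ is $O(L^Ce^{-\ell/2})$, and we drop it. Next we replace each factor which depends on an integrated time by its mollification
$$
\frac1{2\pi}\int e^{i\xi t}\,\frac{\psi_1(L^{-N}\xi)}{\gamma_k+i\xi}\,d\xi,\qquad\psi_1\in C_0^\infty(\R),\quad\psi_1(0)=1 .
$$
The error is $O(L^{-N})$ in $L^1(dt)$, so it is negligible for large $N$. Each $\xi$-integral costs $C\log L$. For fixed $\xi$'s the integral over the time of a vertex is at most $C\ell\lan\Omega/\nu+\xi'\ran^{-1}$, where $\xi'$ does not depend on the momenta. Multiplied by $\rho$, this is majorised by a combination of elementary tensors with coefficients of total sum $\le\ell^2$. So \eqref{size} follows.

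The argument remains valid if some times are frozen. It also applies to derivatives with respect to a common real translation of all momenta, since this translation does not affect the $\Omega$'s.

Two vertices of a closed diagram are {\it partners} if the rest of it consists of four disjoint branches, each attached to either vertex by one edge. A branch may be a single edge.

\begin{lemma}\label{lgraph}
The size of any diagram is at most $C$. It is at most $C\vt$ if the diagram has a vertex $\cN^0$, or has more than two external legs, or is closed and has a vertex without a partner.
\end{lemma}

\begin{proof}
Assume first that there are no vertices $\cN^0$. Take a connected set of vertices, and divide the legs on its boundary into inputs and outputs, both present. We show that the corresponding operator has norm at most $C$.

Join the inputs to a source, the outputs to a sink, and the source to the sink. Suppose that a vertex has a loop, or separates a part of the set from the source and the sink. Then two of its legs have opposite signs and, by the conservation laws, equal momenta. So the operator vanishes. Otherwise the graph is 2-connected. By the theorem on $st$-numberings \cite{LEC}, its vertices can be ordered from the source to the sink so that every other vertex has both an earlier and a later neighbour. Our operator is the product, in this order, of flattenings of the vertices, tensored with identities. So \eqref{flat} gives the bound.

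This proves the first assertion. To gain $\vt$ it suffices to find one vertex and to divide the remaining ones into connected sets, arranged so that each set has inputs and outputs, and the chosen vertex has two of each.

Let there be more than two external legs. Some vertex $\sz$ is joined to three of them by disjoint paths (a path may be just a leg). Remove $\sz$, and enlarge the paths to disjoint connected sets which cover the components they lie in. The fourth edge of $\sz$ leads to one of these sets or to a new component, which by parity also has an external leg. Place before $\sz$ sets which take two of its edges in total, and declare their external legs to be inputs. Place the others after $\sz$, with their external legs as outputs. This gives $\vt$.

Now let the diagram be closed and let $\sx$ have no partner. By translation invariance the size is at most $CL^{-d}$ times the sum over all momenta in a bigger ball. So we may mark any edge we like. Remove $\sx$, keeping its edges as four loose ends. If the rest is disconnected, the quadruple at $\sx$ is trivial and the size vanishes. Otherwise take a minimal tree connecting the ends. Either it contains two disjoint paths which join the ends in pairs, or it consists of four paths issuing from one vertex $\sz$. In the second case, as $\sz$ is not a partner of $\sx$, two of the four paths are linked by a path avoiding $\sz$. Taking a shortest link, we again obtain two disjoint paths. Enlarge them to a partition of the remaining vertices into two connected sets, and mark an edge between the sets. Cut this edge, and use its halves as the input of the first set and the output of the second. With $\sx$ placed between the sets we gain $\vt$.

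Finally, a vertex $\cN^0$ may be replaced by the factor $\rho\le\vt$ and two lines passing through it, which only enlarges the sum. If the lines are chosen along an Euler tour (after joining the external legs at an extra vertex), no component without external legs appears. So the first assertion applies to what is left.
\end{proof}

By the lemma, \eqref{size}, \eqref{poin} and \eqref{t1}, the cumulants of $V(s)$ of orders greater than two tend to zero, uniformly in $s$, $\theta$ and the momenta. It remains to study the spectrum $n^L(s,k)=\E|V_k(s)|^2$.

\subsection{Increments of the spectrum}
Extend $n^L(s)$ to $\R^d$ by multilinear interpolation. These functions are uniformly Lipschitz. By \eqref{t1}, up to an error $C2^{-n}$ they are supported in a compact set depending only on $n$. So they form a precompact subset of $\cM$, and we may assume that it lies in $\cM_0$.

Fix $h=2^{-j}$, put $t=s+h$ and use \eqref{t2}. The terms linear in the Wiener increments on $[s,t]$ have zero mean. So, by Lemma~\ref{lmulti}, we have in the norm of $\cM$ restricted to the lattice
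\begin{equation}\label{incr}
n^L(t)=e^{-2\gamma h}n^L(s)+\E|Z_{st}|^2+2\eps\Re I_1+\eps^2(I_2+2\Re I_3)+O(h^{5/4}),
\end{equation}
$$
I_1=\E\,\bar y_k(t)(Y^1_{st})_k,\qquad I_2=\E|(Y^1_{st})_k|^2,\qquad I_3=3\,\E\,\bar y_k(t)\,\cI[y,y,Y^1_{s\,\cdot}]_k(t).
$$
Here an element of $\X$ stands for the sum of its components. Replace ${\bf v}(s)$ by $x$. This changes $I_1$ by $O(2^{-n}\sqrt h)$, and $I_2,I_3$ by $O(2^{-n}h)$.

\begin{lemma}\label{lchaos}
If $x$ is replaced by the Gaussian vector with the same covariance, then $I_1,I_2,I_3$ change by $o(1)$, uniformly in $s,k,\theta$.
\end{lemma}

\begin{proof}
The diagrams for $I_1$ have one {\it new} vertex, whose time lies in $[s,t]$. Those for $I_2,I_3$ have two. All other vertices have times $\le s$. Let $\sx$ be a new vertex adjacent to the marked edge. The diagrams where the two new vertices are partners are exactly those in which the six factors $x,\bar x$ split into three covariances, each linking the two vertices. Their sum is the Gaussian value, as a pairing within one vertex makes its quadruple trivial. For the same reason the Gaussian value of $I_1$ is zero.

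By Lemma~\ref{lgraph} it remains to treat the case when $\sx$ has an old partner $\sz$. Freeze their times $\tau\ge s\ge\tau'$. The branches carry the momenta $k_0=k,k_1,k_2,k_3$, and the contribution is, up to a constant factor,
$$
\nu^{-1}\iint f_0(k)\,L^{-2d}\sum_{k_1,k_3\ne k}f_1(k_1)f_2(k_2)f_3(k_3)\,e^{\pm i\Omega(\tau-\tau')/\nu}\,d\tau d\tau' .
$$
The values $f_j$ of the branches depend on $\tau,\tau'$. By \eqref{size}, the remark after it and Lemma~\ref{lgraph}, each is $\ell^C$ times a smooth weight. As before we may assume that $\tau'\ge s-\ell$. The region $\tau-\tau'\le\nu\sqrt L$ has area at most $\nu^2L$, so it gives $O(\ell^C\nu L)$. In the other region we put $\sigma=(\tau-\tau')/\nu$ and apply Lemma~\ref{lcount}.ii) with $k'=k_1$. This gives $O(\ell^CR^{-1})$, plus $O(\ell^C\nu^{-1}L^{-d})$ for the omitted trivial quadruples. All these terms tend to zero.
\end{proof}

For a Gaussian $x$ with spectrum $n'$, Wick's formula shows that $I_2+2\Re I_3$ equals
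$$
4\rho^2\sum_{k_1,k_3\ne k}\big(n'_1n'_2n'_3\kappa_0+n'_0n'_1n'_3\kappa_2-n'_0n'_1n'_2\kappa_3-n'_0n'_2n'_3\kappa_1\big)(\Omega/\nu),
$$
$$
\kappa_j(\alpha)=\iint_{0<\tau'<\tau<h}\cos\big(\alpha(\tau-\tau')\big)E_j(\tau,\tau')\,d\tau'd\tau .
$$
Here $E_j=1+O_n(h)$ is a product of damping factors. Taking $\tau-\tau'$ as a variable and integrating by parts twice, we find that $|\kappa_j|\le C_n\lan\alpha\ran^{-2}$. Also $\int\kappa_j\,d\alpha=\pi\int_0^hE_j(\tau,\tau)d\tau=\pi h+O_n(h^2)$. So by Lemma~\ref{lcount}.iv) the expression above is $hK(n')+O_n(h^2)+o(1)$.

As $n$ is arbitrary, $I_1\to0$ in \eqref{incr}. The other terms give
\begin{equation}\label{incr2}
n^L(s+h)=e^{-2\gamma h}n^L(s)+2b^2\!\int_s^{s+h}\!e^{-2\gamma(s+h-\tau)}\theta^2d\tau+\eps^2hK(n^L(s))+O(h\varpi(h))+o(1),
\end{equation}
where $\varpi(h)=h^{1/4}+\inf_n(2^{-n}+C_nh)\to0$ as $h\to0$. By the precompactness, this relation extends from the lattice to a relation in $\cM$. For the same reason the explicit part of its r.h.s. differs by $o(h)$, uniformly, from the value at time $s+h$ of the solution of \eqref{WKE} starting from $n^L(s)$. Enlarging $\varpi$ and using \eqref{contr}, we get for $e(s)=|n^L(s)-m^\theta(s)|_\cM$ that
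$$
e(s+h)\le e^{-h}e(s)+Ch\varpi(h)+o(1),\qquad s\ge0 .
$$
For $s\le h$ we have $e(s)\le C\sqrt h+o(1)$ by \eqref{t1}. Hence $\limsup_L\sup_{s,\theta}e(s)\le C\varpi(h)$. Letting $h\to0$ we complete the proof of Theorem~\ref{tlimit}.\qed

\section{Proof of Theorem \ref{tseries} and Lemma \ref{lmulti}}\label{s5}
\subsection{Proof of the theorem}
Let $\Phi_{st}$ be the flow of \eqref{veq} in $\X$, acting on $\cF_s$-measurable elements. Let $h_0$ be the power of two in $[R^{-1},2R^{-1})$. Fix $M$ such that $M\ge\|{\bf v}(0)\|$ and $e^{-1/4}M+C_Z+1\le M$. The constants may depend on $M$, and $\eps$ is small in terms of $M$.
\medskip

\noindent{\bf Step 1.} {\it Intervals of length $h_0$.} For integrable $f:\R\to\X$ put
$$
\|f\|_\star=\sup_\xi\lan\xi\ran\|\hat f(\xi)\|+L^{-C_0}\|f\|_{C^{1/2}},
$$
where $C_0=C_0(r)$ is large. Mollifying at the scale $L^{-2C_0-22}$ we write $f=f'+f''$, where
$$
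\int\|\widehat{f'}\|\,d\xi\le C\log L\,\|f\|_\star,\qquad\sup\|f''\|\le L^{-10}\|f\|_\star .
$$
Let $\cJ$ be defined as $\cI$, but with $\cN_\tau+\cN^0$ in place of $\cN_\tau$ and with $\tau$ restricted to $[s,s+h_0]$. Its Fourier transform is the symmetrisation of
$$
(\gamma+i\xi)^{-1}\int_s^{s+h_0}e^{-i\xi\tau}(\cN_\tau+\cN^0)(f_1,f_2,f_3)\,d\tau .
$$
Expand each $f_i'$ in exponents and use \eqref{m1}. For the terms with an $f_i''$, for $\cN^0$ and for the H\"older norm use \eqref{m4}. We get
$$
\|\cJ[f_1,f_2,f_3]\|_\star\le C\sqrt{h_0}\,\log^3L\,\prod\|f_i\|_\star ,
$$
and the part due to $\cN^0$ has norm at most $C\rho P\log^3L$.

Let $\|v\|\le C$ and $y(t)=e^{-\gamma|t-s|}v$. Let $Z$ be the stochastic convolution of the force restricted to $[s,s+h_0]$. Then $\|y\|_\star\le C$ and $\|Z\|_\star\le C\sqrt{h_0}$. So the equation $f=y+Z+\eps\cJ[f,f,f]$ is solved by contraction, and $f(t)=\Phi_{st}v$ on $[s,s+h_0]$. Iterating it twice we obtain
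\begin{equation}\label{base}
\|\Phi_{s,s+h_0}v-\Psi_{s,s+h_0}v\|\le\eps(h_0^{3/2}+\rho P)\log^CL\le\eps h_0^{5/4}.
\end{equation}
Also $\|\Phi_{st}v-y(t)\|\le R^{-1/4}$ for $s\le t\le s+h_0$.
\medskip

\noindent{\bf Step 2.} {\it Doubling of the interval.} Let $u=s+h$ and $t=s+2h$, where $h_0\le h\le1/2$. Put $v'=e^{-\gamma h}v$ and $X=Z_{su}+\eps Y^1_{su}(v)$. Splitting the integrals at $u$ we see that
\begin{gather*}
Z_{st}=e^{-\gamma h}Z_{su}+Z_{ut},\qquad Y^1_{st}(v)=e^{-\gamma h}Y^1_{su}(v)+Y^1_{ut}(v'),\\
Y^2_{st}(v)=e^{-\gamma h}Y^2_{su}(v)+Y^2_{ut}(v')+dY^1_{ut}(v')X .
\end{gather*}
With $v''=\Psi_{su}v=v'+X+\eps Y^2_{su}(v)$ it follows that
$$
\Psi_{ut}\Psi_{su}v-\Psi_{st}v=\eps\big[Y^1_{ut}(v'')-Y^1_{ut}(v')-dY^1_{ut}(v')X\big]+\eps\big[Y^2_{ut}(v'')-Y^2_{ut}(v')\big].
$$
By Lemma~\ref{lmulti}, on bounded sets this is $O(\eps h^{3/2})$, and $\Psi_{ut}$ has Lipschitz constant $1+C\eps$.

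Let $M_h=M+3(C_Z+1)(1-\sqrt h)$, and let $e_h$ be the supremum of $\|(\Phi-\Psi)_{s,s+h}v\|$ over all $s$ and all $\|v\|\le M_h$. We show by induction that $e_h\le C_*\eps h^{5/4}$ for dyadic $h\in[h_0,1]$. For $h=h_0$ this is \eqref{base}. If it holds for $h$ and $\|v\|\le M_{2h}$, then for small $\eps$
\begin{equation}\label{onestep}
\|\Phi_{su}v-e^{-\gamma h}v\|\le(C_Z+1)\sqrt h ,
\end{equation}
so that $\|\Phi_{su}v\|\le M_h$. Writing
$$
\Phi_{st}-\Psi_{st}=(\Phi_{ut}-\Psi_{ut})\Phi_{su}+(\Psi_{ut}\Phi_{su}-\Psi_{ut}\Psi_{su})+(\Psi_{ut}\Psi_{su}-\Psi_{st})
$$
we get $e_{2h}\le(2+C\eps)e_h+C\eps h^{3/2}$, where $C$ does not depend on $C_*$. Since $2^{5/4}>2$, the induction closes if first $C_*$ is chosen large and then $\eps$ small.
\medskip

\noindent{\bf Step 3.} {\it Infinite time.} By \eqref{semi} and \eqref{onestep} with $h=1$, the map $\Phi_{s,s+1}$ preserves the ball of radius $M$. For intermediate times we apply \eqref{onestep} along the binary expansion of the time, from long intervals to short ones, and Step~1 on the last piece. After an interval of length $h$ the norm is at most $M_{h/2}+C$. So, using Step~2 with $M+C$ in place of $M$, we find $\eps_1>0$ such that $\|{\bf v}(t)\|\le C$ for all $t$ and $\eps\le\eps_1$. The same argument gives the second estimate in \eqref{t1}. Using Step~2 once more, with $M$ replaced by this bound, we get \eqref{t2}. As $v^{(n)}$ is proportional to $\eps^n$, the first estimate in \eqref{t1} holds for $\eps\le\eps_1/2$.
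\medskip

\noindent{\bf Step 4.} {\it The linearised equation.} Consider ${\bf w}(t)\in\X$ with the components $R^{-d}e^{(t-s)/2}U^{(n)}(t,s)\Pi g'$. Then $\|{\bf w}(s)\|\le C$. The pair $({\bf v},{\bf w})\in\X^2$ solves a cubic equation of the same form as \eqref{veq}, with the damping $(\gamma,\gamma-\frac12)$. By \eqref{semi} its semigroup has norm at most $e^{-t/4}$, and Lemma~\ref{lmulti} covers its nonlinearity. So Steps 1--3 apply, with a smaller $\eps_1$, and give $\|w^{(n)}(t)\|\le C2^{-n}$. Up to a constant factor, the derivative of $w^{(n)}$ in $g'$ is $R^{-d}e^{(t-s)/2}U^{(n)}\Pi$. This proves \eqref{t3}.\qed

\subsection{Two lemmas on random matrices}
We use the Maurey--Pisier inequality \cite[Theorem 2.2]{Pis}. If $f$ is a polynomial function of Gaussian data $\zeta$ with values in a finite-dimensional normed space, and $\zeta'$ is an independent copy of $\zeta$, then
\begin{equation}\label{MP}
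\|f-\E f\|_{L^p}\le\tfrac\pi2\,\|Df(\zeta)\zeta'\|_{L^p},\qquad p\ge1 .
\end{equation}

\begin{lemma}\label{lMP}
Let $F$ be a complex $q$-linear map with values in a finite-dimensional normed space. Let $x_i$ be $v_i$ or $\bar v_i$, where $v_i$ is a field of order $n_i$, and let $1\ge1/p\ge1/p_0+\sum n_i/P$. Then
$$
\|F(x_1,\dots,x_q)\|_{L^p}\le C_q\sum_{J\subset\{1,\dots,q\}}\ \prod_{i\in J}|v_i|_0\ \big\|\E_xF(\zeta_J,x_{J^c})\big\|_{L^{p_0}} .
$$
Here $\zeta_i$, $i\in J$, are new independent standard real Gaussian vectors, substituted for $x_i$, and $\E_x$ averages the remaining arguments. Only the sets $J$ with $|J^c|$ even contribute.
\end{lemma}

\begin{proof}
By \eqref{MP} the l.h.s. is at most $\|\E F\|+\frac\pi2\sum_i\|F(\dots,Dx_i\,\zeta',\dots)\|_{L^p}$. For fixed $\zeta$ the vector $Dx_i\,\zeta'$ is Gaussian, with real covariance at most $\|Dv_i\|_{op}^2$ times the identity. By adding an independent centred Gaussian vector we make the covariance equal to this bound, and by Jensen's inequality this only increases the norm. Now separate the real and imaginary parts, and take out $\|Dv_i\|_{op}$ by H\"older's inequality. Then repeat the argument for the other $q-1$ arguments, conditionally on $\zeta_i$.
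\end{proof}

On balls $|\Omega|/\nu\le L^3/2$. For a function $\kappa$ on $\R$ or $\R^2$ let $\kappa_j$ be the supremum of $|\kappa|$ on the unit cube centred at the integer point $j$. Let $[\kappa]_p$ be the $\ell^p$-norm of $(\kappa_j)_{|j|\le L^3}$.

\begin{lemma}\label{lGauss}
Let $F$ be either a tensor with four legs, $|F|\le\rho|\kappa(\Omega/\nu)|$, or a tensor with six legs, indexed by two quadruples joined by an inner edge, $|F|\le\rho^2|\kappa(\Omega/\nu,\Omega'/\nu)|$. Let it be supported on non-trivial quadruples with the legs in balls. Contract all legs but two with independent standard real Gaussian vectors. Then the resulting matrix $X$ satisfies
$$
\big(\E\tr(X^*X)^{P/2}\big)^{1/P}\le C\big([\kappa]_2+R^{-2}[\kappa]_1\big).
$$
\end{lemma}

\begin{proof}
Moments of Gaussian monomials are non-negative, so we may replace $F$ by the majorant $\sum\kappa_jF_j$, where $F_j$ is an elementary tensor or a product of two of them. We split it into a bounded number of parts by prescribing, at each vertex, the weak lexicographic order between the momenta of the legs of equal sign. For one part we estimate the quantities $\mathfrak s$ and $\mathfrak x$ from Lemma~\ref{lK}. By \eqref{par} it suffices to show that
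$$
\mathfrak s\le C[\kappa]_2+C\vt[\kappa]_1,\qquad\mathfrak x\le C\vt[\kappa]_1 .
$$

Call a flattening a {\it cut} if it separates one leg from the others, or the three legs of one vertex from those of the other. A cut is block-diagonal with respect to the momentum of the corresponding edge. By Lemma~\ref{lcount}.i) each block has Hilbert--Schmidt norm at most $C[\kappa]_2$.

Any other flattening of $F_j$ has norm at most $C\vt$. For four legs this is \eqref{flat}. For six legs we may assume, after a transposition, that the first vertex has exactly one row leg. Then the second has at least one. Regard the inner edge as a row index for the first vertex and as a column index for the second, and use \eqref{flat}. This gives the bound for $\mathfrak s$.

For $\mathfrak x$ we must show that $\|\cG(F_j,F_{j'})\|\le C\vt^2$ for each partition $(\sC,\sU,\sV)$. By \eqref{Gflat} we may assume that both $\sU$ and $\sV$ are separated from the other legs by cuts. For two elementary tensors consider the contraction over two legs,
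$$
B(u,w;u',w')=\sum_{c_1,c_2}T(c_1,c_2,u,w)T'(c_1,c_2,u',w').
$$
By Lemma~\ref{lcount}.i), $B\le\rho\vt$. Besides, $B$ is supported on quadruples for which $\Omega/\nu$ lies in an interval of length $4$. So
\begin{equation}\label{bubble}
\text{on non-trivial quadruples}\quad B\le\vt\,(T''+T'''),
\end{equation}
with elementary $T'',T'''$. The rest of $B$ is supported where $(u',w')=(u,w)$ or $(u',w')=(w,u)$. The second case requires that $u$ and $w$ have equal signs, and then the prescribed order reduces it to the first. By \eqref{flat} and \eqref{par} we conclude that
\begin{equation}\label{bubble2}
\|B\|_{wu'|w'u}\le C\vt^2,\qquad\|B\|_{1|3}\le C\vt+C\rho\vt L^{d/2}\le C\vt .
\end{equation}
The first bound settles the case of four legs. For six legs there are three cases.

a) $\sU$ and $\sV$ are single legs of one vertex. Summation over the legs of the other vertex gives a bounded factor, and we are back to four legs.

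b) One of the sets is a single leg, and the other consists of the three legs of the other vertex. Then $\cG$ is the first matrix in \eqref{bubble2}, multiplied on both sides by $1|3$ flattenings.

c) $\sU=\{u\}$ and $\sV=\{w\}$ belong to different vertices. Then
$\cG=\sum_{l,l'}B_1(u,l;u',l')B_2(w,l;w',l')$. This is the composition of $B_2:w'\mapsto(w,l,l')$ and $B_1:(u,l,l')\mapsto u'$, and the second bound in \eqref{bubble2} applies to both.
\end{proof}

\subsection{Proof of Lemma \ref{lmulti}}
\noindent{\bf Step 1.} {\it Reductions.} We may assume that each $v_i$ has a single order and is supported in a ball. Then the result also is supported in a ball, and we must estimate its norm $|\cdot|_1$. For $t\ge0$ write
$$
e^{-\gamma_kt}=\int e^{i\xi t}\pi_\xi(k)\,d\xi,\qquad\pi_\xi(k)=\frac{\gamma_k}{\pi(\gamma_k^2+\xi^2)} .
$$
On a ball with centre $k_*$ we have $|\partial^\alpha\pi_\xi|\le C_\alpha\pi_\xi(k_*)$, and $\int\pi_\xi(k_*)d\xi=1$. The same holds for $\gamma-\frac12$. So each semigroup may be replaced by an exponent $e^{i\xi t}$ times a smooth weight. By \eqref{mult} we can drop these weights, except the one on the inner edge in \eqref{m2} and the one on the noise in \eqref{m3}. We denote it by $f$. The time integrals become the kernels
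$$
\kappa^1(\alpha)=\int_s^te^{i(\alpha+\xi)\tau}d\tau,\qquad
\kappa^2(\alpha,\alpha')=\iint_{s<\tau'<\tau<t}e^{i(\alpha+\xi)\tau+i(\alpha'+\xi')\tau'}d\tau'd\tau .
$$
For $\xi=\xi'=0$ we have $|\kappa^1|\le C\lan\alpha\ran^{-1}$ and $|\kappa^2|\le C\lan\alpha'\ran^{-1}(\lan\alpha\ran^{-1}+\lan\alpha+\alpha'\ran^{-1})$. These bounds and the Plancherel--P\'olya inequality give, for all $\xi,\xi'$,
\begin{equation}\label{kern}
[\kappa^1]_2\le C\sqrt h,\qquad[\kappa^2]_2\le Ch,\qquad[\kappa^1]_1+[\kappa^2]_1\le C\ell .
\end{equation}

The operator $L(\Theta_e-1)$ obeys the discrete Leibniz rule, and it transforms $f$ into another smooth weight. So it suffices to bound the norm $|\cdot|_0$ of the result, assuming that $|v_i|_0\le1$ for one arbitrary argument, which we call {\it rough}, and $|v_i|_1\le1$ for the others.

The derivative of a multilinear expression is a sum of terms $X\,Dx_i$. Here $X$ is the matrix whose row is the output leg, whose column is the $i$-th leg, and whose other legs are contracted with the other fields. The order of the result exceeds the sum of the orders of the arguments. Hence we may take out $Dx_i$ by H\"older's inequality and apply Lemma~\ref{lMP} to $X$ with $p_0=P$. Thus it remains to bound the $L^P$-norms of the operator norms of the matrices
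$$
X_J=\E_xX(\zeta_J,x_{J^c}).
$$

\noindent{\bf Step 2.} {\it One vertex.} The matrix $X_\emptyset$ vanishes, since a covariance within a vertex makes its quadruple trivial. For $|J|=2$, Lemma~\ref{lGauss} and \eqref{kern} give $C\sqrt h$. This proves \eqref{m1}. With $|\kappa|=1$ we get the first estimate in \eqref{m4}. For $\cN^0$ the matrices $X_J$ are diagonal, with the entries $O(\rho)$ or $i\rho\,\zeta_{1k}\zeta_{2k}$. This gives the second.

The expression in \eqref{m3} is a stochastic integral over $\tau'\in[s,t]$ of a one-vertex form with the arguments $v_1,v_2,f\,d\beta(\tau')$. Its kernel $\kappa_{\tau'}$ is a bounded factor times $\int_{\tau'}^te^{i(\alpha+\xi)\tau}d\tau$. The derivative with respect to $\beta|_{[s,t]}$ has norm at most $C(\int\|X_{\tau'}\|^2d\tau')^{1/2}$, where $X_{\tau'}$ is a matrix as above. So it contributes $Ch$.

For the derivative which falls on $v_1$ we apply Lemma~\ref{lMP} to $v_2$, conditionally on the increments of $\beta$ on $[s,t]$. We obtain a matrix as in Lemma~\ref{lGauss}, with $\kappa(\alpha)\zeta_{2l}$ replaced by $\int\kappa_{\tau'}(\alpha)d\beta_l$ or by its analogue with $\bar\beta_l$. These variables are Gaussian and independent for different $l$. Their standard deviations are at most $\tilde\kappa(\alpha)=C\sqrt h\min(h,|\alpha+\xi|^{-1})$. By Wick's formula and the Cauchy inequality the trace moment is at most that for the kernel $\tilde\kappa$. So we get $Ch$ again, and \eqref{m3} is proved.
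\medskip

\noindent{\bf Step 3.} {\it Two vertices, $J\ne\emptyset$.} For $|J|=4$ the bound $Ch$ follows from Lemma~\ref{lGauss} and \eqref{kern}.

Let $|J|=2$. Two legs are contracted with a covariance $n$, $|n|\le C$, and they must belong to different vertices. So the vertices are joined by two edges, and the four other legs form a quadruple. By \eqref{bubble}, its non-trivial values give a tensor as in Lemma~\ref{lGauss} with $[\kappa]_1\le C\vt\ell\le h$.

If this quadruple is trivial, then the two free legs of the second vertex repeat, with opposite signs, the momenta $k,k'$ of the free legs of the first one. Here $k$ is the output. Then $\Omega'=-\Omega$, and up to a sign the tensor equals
$$
G(k,k')=\rho^2\sum n\,f\,\kappa^2(\Omega/\nu,-\Omega/\nu).
$$
The sum is over the non-trivial completions of $(k,k')$, and $n,f$ are evaluated on the two joining edges. (If the momenta can be repeated in two ways, we treat the two tensors separately.) Substitute $\tau-\tau'=\nu\sigma$ and integrate in $\tau'$. Since $\rho^2\nu=L^{-2d}$, we find that
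\begin{equation}\label{GH}
|G(k,k')|\le ChL^{-d}\big(|H(k,k')|+1\big),
\end{equation}
where $H$ is as in Lemma~\ref{lcount}.iii), with the weights proportional to $n$ and $f$. The term $1$ accounts for the trivial completions. So $\sum|G|^2\le Ch^2$ by \eqref{H1}. Also $|G|\le C\rho\vt\ell$, so the sum of $|G|^2$ over any row or column is at most $\vt^2$.

Depending on the position of the column leg, our matrix is
$$
\big(G(k,k')\zeta_{1k}\zeta_{2k'}\big)_{k,k'}\qquad\text{or}\qquad{\rm diag}_k\sum_{k'}G(k,k')\zeta_{1k'}\zeta_{2k'} .
$$
We use hypercontractivity: $\|Q\|_{L^P}\le P^{j/2}\|Q\|_{L^2}$ for a Gaussian polynomial $Q$ of degree $j$, see \cite{Jan}. The squared Hilbert--Schmidt norm of the first matrix has degree four, mean at most $Ch^2$ and variance at most $C\vt^2h^2$. So its $L^P$-norm is at most $Ch^2+CP^2\vt h\le Ch^2$. The norm of the second matrix has $L^P$-norm at most $CP\vt\le h$.
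\medskip

\noindent{\bf Step 4.} {\it Two vertices, $J=\emptyset$.} The matrix $X_\emptyset$ vanishes unless the row and the column legs have opposite signs, and then it is diagonal. So these legs belong to different vertices. The $k$-th diagonal entry is $\E F_k(x_1,x_2,x_3,x_4)$, where the form $F_k$ has two arguments at each vertex. Let $l$ be the momentum of the inner edge. By Lemma~\ref{lcount}.i),
$$
\|F_k\|_{HS}^2\le C\rho^4\sum_{j,j'}(\kappa^2_{jj'})^2\sum_lN_j(k,l)N_{j'}(k,l)\le Ch^2\rho^4L^{3d}\nu^2=Ch^2L^{-d}.
$$
Number the arguments so that none of $x_2,x_3,x_4$ is rough, and consider the vector $Y=F_k(\cdot,x_2,x_3,x_4)$. By \eqref{poin},
$$
|\E F_k|\le CL^{d/2}\|Y\|_{L^2(\ell^2)} .
$$
Apply Lemma~\ref{lMP} to $Y$, with $p=2$ and $p_0=4$. The term with three Gaussian vectors is at most $C\|F_k\|_{HS}$. In a term with one Gaussian vector $\zeta$, two of the fields $x_2,x_3,x_4$ are contracted across the vertices. Conservation of momentum then forces the leg of $\zeta$ to repeat the momentum $k'$ of the first leg. So this term is the vector $(\pm G(k,k')\zeta_{k'})_{k'}$, with $G$ as in Step~3. Now the covariance $n$ is Lipschitz, so \eqref{GH} and \eqref{H2} give $\sum_{k'}|G(k,k')|^2\le Ch^2L^{-d}$. Altogether $|\E F_k|\le Ch$, and \eqref{m2} is proved.\qed

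\appendix
\section{A Khintchine inequality without logarithms}
Let $F,F'$ be real tensors with the same legs. For a partition of the legs into three non-empty sets $\sC,\sU,\sV$, with multi-indices $c,u,w$, define the matrix
$$
\cG(F,F')_{(w,u'),(w',u)}=\sum_cF(c,u,w)F'(c,u',w').
$$
Its bilinear form is
$$
\sum_{c,w,w'}\Big(\sum_uF(c,u,w)y(w',u)\Big)\Big(\sum_{u'}F'(c,u',w')x(w,u')\Big).
$$
So by the Cauchy inequality and by symmetry
\begin{equation}\label{Gflat}
\|\cG(F,F')\|\le\min\big(\|F\|_{\sU|\sC\sV}\|F'\|_{\sU|\sC\sV},\ \|F\|_{\sV|\sC\sU}\|F'\|_{\sV|\sC\sU}\big).
\end{equation}

\begin{lemma}\label{lK}
Let $F$ have $q+2$ legs. Let $\mathfrak s$ be the largest norm of its flattenings, and $\mathfrak x^2$ the largest norm of the matrices $\cG(F,F)$. Let $X$ be the matrix, of size at most $N$, obtained by contracting $q$ legs with independent standard real Gaussian vectors $\zeta_1,\dots,\zeta_q$. Then for even $P$
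$$
\big(\E\tr(X^*X)^{P/2}\big)^{1/P}\le C_qN^{1/P}\big(\mathfrak s+P^{q/2}\mathfrak x\big).
$$
\end{lemma}

\begin{proof}
In the Gaussian $L^2$-space the multiplication by $\zeta_{il}$ is $\sa_{il}+\sa_{il}^*$, where $\sa_{il}=\partial/\partial\zeta_{il}$ and $[\sa_{il},\sa^*_{i'l'}]=\delta_{ii'}\delta_{ll'}$. Let $\cal P$ be the space of vector-valued polynomials of degree at most $P$ in each $\zeta_i$. The l.h.s. is at most $N^{1/P}$ times the norm of the compression to $\cal P$ of the multiplication by $X$.

On $\cal P$ the map $\psi\mapsto(\sa_{il}\psi)_l$ has norm at most $\sqrt P$. Consider an operator in which creations stand to the left of annihilations, with at most one of each kind for every $i$. It follows that its compression has norm at most $P^q$ times the norm of its matrix of coefficients, the indices of creations being rows and those of annihilations columns.

Write $X=\sum_JX_J$, where in $X_J$ the legs from $J\subset\{1,\dots,q\}$ carry creations and the other Gaussian legs carry annihilations. Let $F_J$ be the flattening whose rows are the row leg of $X$ and the legs from $J$. Let $\sV$ be the set of the remaining legs. Then $X_J={\sf A}_J^*F_J{\sf A}_{J^c}$, where ${\sf A}_J$ is the column of all products of annihilations, one for each $i\in J$.

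In $X_J^*X_J$ commute ${\sf A}_J$ with ${\sf A}_J^*$. The term where all legs from $J$ are contracted is $Y^*Y$, with $Y=F_J{\sf A}_{J^c}$. In every other term a non-empty set $\sU\subset J$ is not contracted. Such a term is ordered as above, and its matrix is $\cG(F,F)$. Hence $\|X_J\|^2\le\|Y\|^2+2^qP^q\mathfrak x^2$ on $\cal P$.

The operator $Y$ does not raise the degrees, so $\|Y\|^2$ is at most the norm of the compression of $YY^*$. In $YY^*$ commute ${\sf A}_{J^c}$ with ${\sf A}_{J^c}^*$. The fully contracted term is $F_JF_J^*$, and the matrices of the other terms again have the form $\cG(F,F)$. Therefore $\|X_J\|^2\le\mathfrak s^2+2^{q+1}P^q\mathfrak x^2$.
\end{proof}

\section{Proof of Lemma \ref{lcount}}\label{aB}
Related bounds for generic forms were obtained in \cite{CG}.
\medskip

\noindent{\bf Step 1.} {\it The set of matrices.} We require that, with constants depending on $A$,
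\begin{gather}
|m\wedge Ay|\ge C^{-1}(|m||y|)^{-2/3}\qquad\text{for all }m,y\in\Z^d\setminus0,\label{D1}\\
\sum_{0<|y|\le Y}\meas\big\{|s|\le S:\dist(sAy,\Z^d\setminus0)\le\varrho\big\}\le C\log^6(YS/\varrho)\,Y^dS\varrho^d\label{D2}
\end{gather}
for all $Y,S,\varrho^{-1}\in\{4,8,16,\dots\}$.

Let $A$ be uniformly distributed in a bounded open set of symmetric matrices. Then $Ay$ has density at most $C|y|^{-d}$, supported in $\{|z|\le C|y|\}$. So the probability that $|m\wedge Ay|\le(|m||y|)^{-2/3}$ is at most $C(|m||y|)^{-5(d-1)/3}$, which is summable for $d\ge3$. The mean of the l.h.s. of \eqref{D2} is at most $CY^dS\varrho^d$. By Chebyshev's inequality and the Borel--Cantelli lemma both conditions hold for almost every $A$.
\medskip

\noindent{\bf Step 2.} {\it Return times.} Put $\Sigma=R/\nu$. For $q\in\Z^d_L$, $0<|q|\le R^4$, set
$$
W(q)=\meas\big\{|\sigma|\le4\Sigma:\dist(\sigma Aq,2\pi L\Z^d\setminus0)\le R^2\big\}.
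$$
We claim that
\begin{equation}\label{W}
L^{-d}\sum_qW(q)\lessapprox L^{-1+\delta},\qquad W(q)\lessapprox L^{4/5+\delta}.
\end{equation}
Substitute $q=y/L$ and $\sigma=2\pi L^2s$, and let $S=RL^\delta$, $\varrho=R^2/L$. Then the first bound follows from \eqref{D2}.

For the second, let $Q$ be the set of integer points within the distance $\varrho$ of the segment $\{sAy:|s|\le S\}$. It contains $0$, and $W\le CL^2\varrho\,(|Q|-1)/|y|$. Assume that $|Q|>1$, and let $m_0$ be a shortest non-zero difference of its points. Then $|Q|-1\le CS|y|/|m_0|$, which suffices if $|m_0|\ge L^{1/5}$.

Otherwise cut the segment into at most $1+CS|y|\varrho\lessapprox L^\delta$ pieces of length at most $(C_1\varrho)^{-1}$, with a large $C_1$. A difference $m$ of two points of $Q$ near one piece satisfies $|m\wedge m_0|\le C\varrho(|m|+|m_0|)<1$. So $m=jm_1$, where $m_1$ is the primitive vector parallel to $m_0$, and $|j|\,|m_1\wedge Ay|\le C\varrho|y|$. By \eqref{D1}, $|j|\lessapprox\varrho|y|L^{4/5}$. Hence $|Q|-1\lessapprox\varrho|y|L^{4/5+\delta}$, and \eqref{W} follows.

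In particular $L^{-d}\sum W^2\lessapprox L^{-1/5+2\delta}$. This is a negative power of $L$, as $\delta<1/10$.
\medskip

\noindent{\bf Step 3.} {\it Long times.} Let the weights be $R$-smooth, and let $|\chi|\le1$ be supported in $\{\sqrt L\le|\sigma|\le\Sigma\}$. We show that
\begin{equation}\label{long}
\int_{-\Sigma}^\Sigma|S_{kk'}|\,d\sigma\lessapprox L,\qquad\Big\|\int\chi\,S_{k\,\cdot}\,d\sigma\Big\|_*\le R^{-1}.
\end{equation}

For opposite signs the phase in \eqref{chan} is linear in $x$. By Poisson's formula $|S_{kk'}(\sigma)|\le L^{-10}$ unless $\dist(2\sigma Aq,2\pi L\Z^d)\le R^2$, where $q=k-k'$. The non-zero lattice points contribute at most $CW(q)$ to $\int|S|$. The origin contributes $\lessapprox|q|^{-1}\le L$. In the range $|\sigma|\ge\sqrt L$ it matters only if $|q|\lessapprox L^{-1/2}$, and $L^{-d}\sum|q|^{-2}\lessapprox L^{-1/2}$ over these $q$. As $\eta$ is small, this proves \eqref{long} for opposite signs, and also assertion ii).

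For equal signs put $z=x-\frac12(k+k')$ and $z'=\frac12(k-k')$. Then $\pm\Omega=2\omega_z-2\omega_{z'}$, and $z$ runs over one of the $2^d$ cosets of $\Z^d_L$ in $\frac12\Z^d_L$. For a smooth weight $\phi$ and such a coset let
$$
K_\xi(\sigma)=L^{-d}\sum_z\phi(z)e^{i\xi\cdot z+2i\sigma\omega_z}.
$$
By Weyl's differencing and Poisson's formula, $|K_\xi|\le\cK$, where
$$
\cK(\sigma)^2=CL^{-d}\,\#\big\{|q|\le C:\dist(4\sigma Aq,2\pi L\Z^d)\le R^2\big\}.
$$
The origin of $2\pi L\Z^d$ contributes here $\lessapprox L^{-d}+|\sigma|^{-d}$. So by \eqref{W} and the Cauchy inequality
\begin{equation}\label{KK}
\int_{\sqrt L\le|\sigma|\le\Sigma}\cK^2d\sigma\lessapprox L^{-1+\delta},\qquad\int_{-\Sigma}^\Sigma\cK\,d\sigma\lessapprox L^{1/2+\delta}.
\end{equation}
Expand $f_1$ and $f_2$ in Fourier integrals. For $k'$ with a given coset, $S_{kk'}(\pm\sigma)$ becomes a superposition of the functions $K_\xi(\sigma)e^{-2i\sigma\omega_{z'}}$. Its total mass is $\lessapprox1$, and its coefficients depend on $k'$ only through unimodular factors. This gives the first bound in \eqref{long}.

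The function $\Phi(E)=\int\chi(\pm\sigma)K_\xi(\sigma)e^{-i\sigma E}d\sigma$ has its spectrum in $[-\Sigma,\Sigma]$. The number of $k'$ for which $2\omega_{z'}$ lies in an interval of length $\Sigma^{-1}$ is at most $CL^d\Sigma^{-1}\int_{-\Sigma}^\Sigma\cK$. So by the Plancherel--P\'olya inequality and \eqref{KK},
$$
\|\Phi(2\omega_{z'})\|_*^2\le C\int_{-\Sigma}^\Sigma\cK\,d\sigma\int|\Phi|^2dE\lessapprox L^{-1/2+2\delta}.
$$
This proves the second bound in \eqref{long}.
\medskip

\noindent{\bf Step 4.} {\it Short times.} If one weight, say $f_2$, is smooth and the other is bounded, then
\begin{equation}\label{short}
\|S_{k\,\cdot}(\sigma)\|_*\le C\lan\sigma\ran^{-d/2},\qquad|\sigma|\le\sqrt L .
\end{equation}
Indeed, up to a unimodular factor, $L^d\sum_{k'}f_0(k')S_{kk'}$ is a Fourier coefficient of the product of the three functions $\sum_lf_j(l)e^{\pm i(l\cdot z+\sigma\omega_l)}$, $j=0,1,2$, of $z\in\T^d_L$. By Poisson's formula and the stationary phase method the last function is $O(L^d\lan\sigma\ran^{-d/2})$. We estimate the other two in $L_2$, and get \eqref{short} by duality.
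\medskip

\noindent{\bf Step 5.} {\it End of the proof.} Majorise the indicator of $[-1,1]$ by a non-negative Schwartz function with spectrum in $[-1,1]$, and the indicators of balls by smooth weights. Then $N_j\le CL^d\nu\,|\int\chi S\,d\sigma|$, where $|\chi|\le1$ is supported in $[-\nu^{-1},\nu^{-1}]$. Since $\rho L^{d+1}\nu=L^{-\delta/2}$ and $d\ge3$, assertion i) follows from \eqref{long} and \eqref{short}.

To prove \eqref{H2}, extend the Lipschitz weight to $\R^d$ and write it as an $R$-smooth weight plus $O(R^{-1})$. For the first part use \eqref{long} and \eqref{short}. For the second use the bound $|\int e^{i(\xi+\Omega)\sigma}\chi\,d\sigma|\le C\nu^{-1}\lan(\xi+\Omega)/\nu\ran^{-1}$ and assertion i). This part contributes $CR^{-1}\log L$.

To prove \eqref{H1}, fix the signed sum $q$ of $k$ and $k'$. Then $\Omega=E-E'$, where $E$ depends only on $k$ and $E'$ only on $x$. Let $\lambda_q$ and $\lambda'_q$ be $L^{-d}$ times the counting measures of the values of $E$ and $E'$. Take a Schwartz function $\psi$ with $\hat\psi=1$ on $[-1,1]$, and let $\psi_\nu=\nu^{-1}\psi(\cdot/\nu)$. We have $H(k,k')=\Phi_q(E)$, where $\Phi_q$ is obtained by applying the Fourier multiplier $2\pi e^{i\xi\sigma}\chi(\sigma)$ to a function bounded in modulus by $|\psi_\nu|*\lambda_q'$. A multiplier of bounded variation is bounded in $L^3(\R)$, see \cite[Corollary 3.8]{Duo}. As $\Phi_q=\psi_\nu*\Phi_q$, it follows that
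$$
\int|\Phi_q|^2d\lambda_q\le C\int|\Phi_q|^2\,(|\check\psi_\nu|*\lambda_q)\,dE\le C\big\||\psi_\nu|*\lambda'_q\big\|_{L^3}^2\,\big\||\check\psi_\nu|*\lambda_q\big\|_{L^3},
$$
where $\check\psi_\nu(E)=\psi_\nu(-E)$. Divide $\R$ into intervals $I$ of length $\nu$. By i),
$$
\sum_q\big\||\check\psi_\nu|*\lambda_q\big\|^3_{L^3}\le C\nu^{-2}\sum_{q,I}\lambda_q(I)^3\le C\nu^{-2}L^{-3d}\sum_{k,k'}N_0(k,k')^2\le CL^d ,
$$
and the same holds for $\lambda'_q$. The l.h.s. of \eqref{H1} equals $L^{-d}\sum_q\int|\Phi_q|^2d\lambda_q$, so \eqref{H1} follows by H\"older's inequality.

In iv) we may take $k=0$, by translation. By i), the measures $\rho^2\sum\delta_{(k_1,k_3,\Omega/\nu)}$ are uniformly bounded on products of a compact set and a unit interval. So it suffices to treat $F=\phi_1(k_1)\phi_3(k_3)\int\chi(s)e^{is\alpha}ds$, with $\phi_1,\phi_3,\chi\in C_0^\infty$. Then, up to $O(\nu^{-1}L^{-d})$, the sum equals
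$$
\int\chi(\nu\sigma)\,L^{-d}\sum_{k'\ne0}\phi_1(k')S_{0k'}(\sigma)\,d\sigma ,
$$
where $S$ is formed with the weight $\phi_3$. By \eqref{long}, \eqref{short} and dominated convergence it tends to
$$
\chi(0)\iint\phi_1\phi_3\,e^{i\sigma\Omega}dk_1dk_3\,d\sigma=2\pi\chi(0)\int\phi_1\phi_3\,\delta(\Omega)\,dk_1dk_3 ,
$$
which is the required limit.\qed

\end{document}
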